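\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,cite,amsmath,amstext}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}

\theoremstyle{definition}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{example}{Example}[section]

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}
\newcommand{\hvol}{\widehat{\vol}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}

\title{Mobility And Volume Of Curve Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
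\begin{document}

\begin{abstract}
We prove the conjecture of Lehmann and Xiao that the mobility of a curve class equals its volume, on smooth complex projective varieties of every dimension. The main step is a Clifford-type inequality governed by the slopes of the normal bundle, which we obtain by reduction modulo $p$. As applications, we show that complete intersections of any codimension pass through asymptotically the largest possible number of general points, and we obtain a Morse-type inequality for the mobility of curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\geq 2$. The volume of a line bundle $L$ on $X$,
$$\vol(L)=\limsup_{m\to\infty}\frac{h^0(X,mL)}{m^n/n!},$$
counts sections, and at the same time it is governed by intersection numbers. For instance, nef classes $P,A$ satisfy the algebraic Morse inequality
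\begin{equation}\label{eq morse}
\vol(P-A)\geq P^n-nP^{n-1}\cdot A
\end{equation}
(see \cite[Theorem 2.2.15 and Example 2.2.33]{Laz04}). The extension of \eqref{eq morse} to transcendental $(1,1)$-classes is due to \cite{WN19} on projective manifolds and to \cite{Tos26} on compact K\"ahler manifolds.

Xiao \cite{Xia14} found a Morse-type bigness criterion for differences of movable $(n-1,n-1)$-classes. In \cite{Xia17} he introduced the volume of a pseudo-effective curve class $\alpha$:
$$\hvol(\alpha)=\inf_{A\text{ big and nef}}\left(\frac{A\cdot\alpha}{\vol(A)^{1/n}}\right)^{n/(n-1)}.$$
For movable $\alpha$, the same infimum over all big divisor classes is denoted by $\mathfrak{M}(\alpha)$; for other classes one sets $\mathfrak{M}(\alpha)=0$. Thus $\mathfrak{M}\leq\hvol$. Lehmann and Xiao \cite{LX16} showed that $\hvol$ has Zariski decompositions, is differentiable on the big cone and obeys a Morse-type criterion. What has been missing is a proof that it counts curves in the way that $\vol$ counts divisors.

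The relevant count was proposed in \cite{DELV11} and developed by Lehmann \cite{Leh16}. Let $\alpha$ be an integral numerical class of $k$-cycles, $0<k<n$. Its \emph{mobility count} $\mc(\alpha)$ is the largest $b$ such that $b$ general points of $X$ lie on an effective cycle of class $\alpha$ (and is $0$ if $\alpha$ is not effective). Its \emph{mobility} is
$$\mob(\alpha)=\limsup_{m\to\infty}\frac{\mc(m\alpha)}{m^{n/(n-k)}/n!}.$$
By \cite[Theorem 1.2]{Leh16}, $\mob$ extends to a continuous homogeneous function on $N_k(X)$ which is positive exactly on big classes. For divisors it is the volume. For curves there is the following conjecture.

\begin{conjecture}\label{conj}
(see \cite[Conjecture 3.1]{Xia17}, \cite[Question 1.10]{Leh16}, \cite[Theorem 1.3 and Conjecture 1.4]{LX19})
Every pseudo-effective curve class $\alpha$ on $X$ satisfies $\mob(\alpha)=\hvol(\alpha)$.
\end{conjecture}

Xiao \cite{Xia17} compared the two functions up to constants. Lehmann and Xiao \cite[Theorem 1.3]{LX19} then proved
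\begin{equation}\label{eq LX}
\hvol(\alpha)\leq\mob(\alpha)\leq n!\,\hvol(\alpha),
\end{equation}
and reduced the conjecture to the classes $A^{n-1}$ with $A$ ample. They also identified $\hvol$ with the weighted mobility, a variant defined by points of high multiplicity. The factor $n!$ is the gap between the two counts: on a linear system a point of large multiplicity $m$ imposes about $m^n/n!$ conditions, whereas a simple point imposes a whole condition. Arguments with Seshadri constants do not see this difference. (For the related problem in which one minimizes the genus instead of the class, see \cite{CLM26}.)

\begin{example}
In $\PP^n$, complete intersections of $n-1$ hypersurfaces of degree $s$ have degree $d=s^{n-1}$ and pass through about $d^{n/(n-1)}/n!$ general points. For the class $\ell$ of a line, Conjecture \ref{conj} says that no curves do asymptotically better, that is, $\mob(\ell)=1$. For $n=3$ this prediction goes back to Perrin \cite{Per87}; see \cite[Section 6]{Leh16}.
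\end{example}

Our main result proves the conjecture in every dimension, with a linear error term in the upper bound.

\begin{theorem}\label{thm main}
Let $X$ be a smooth complex projective variety of dimension $n\geq2$. There is an ample $\mathbb{Q}$-divisor $B$ on $X$ with the following properties.
\begin{enumerate}
\item If an irreducible curve $\Gamma\subset X$ contains $b$ very general points, then $b\leq \mathfrak{M}(\Gamma)/n!+B\cdot\Gamma$.
\item Every pseudo-effective integral curve class $\alpha$ satisfies
$$\mc(\alpha)\leq\frac{\hvol(\alpha)}{n!}+B\cdot\alpha.$$
\end{enumerate}
Consequently $\mob(\alpha)=\hvol(\alpha)$ for every pseudo-effective class $\alpha\in N_1(X)$.
\end{theorem}

A curve through many general points has a normal bundle with many sections; this is the starting point of \cite{Per87}. Clifford's theorem bounds the number of sections of a special line bundle by about half of its degree. We need the factor $1/n!$ in place of $1/2$, and it has to come from the $n$-dimensional variety in which the curve lies. The next theorem provides it.

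For a vector bundle $E$ of rank $r$ on a smooth projective curve $C$, we write $\mu_1(E)\geq\dots\geq\mu_r(E)$ for the Harder--Narasimhan slopes, repeated according to rank. For a non-constant morphism $f:C\to X$, the normal bundle $N_f$ is the quotient of $f^*T_X$ by the saturation of $T_C$.

\begin{theorem}\label{thm clifford}
Let $X$ be a smooth complex projective variety of dimension $n\geq2$. There is an ample $\mathbb{Q}$-divisor $B$ on $X$ such that, for every non-constant morphism $f:C\to X$ from a smooth connected projective curve and every vector bundle $E$ of rank $r$ on $C$,
$$h^0(C,E)\leq\sum_{i=1}^r\int_{[0,1]^{n-1}}\Big(\mu_i(E)+\deg f^*B-\sum_{j=1}^{n-1}\mu_j(N_f)\,t_j\Big)_+dt.$$
Here $x_+=\max(x,0)$. For $X=\PP^n$ one can take $B$ to be $\frac{n+1}{2}$ times a hyperplane.
\end{theorem}

\begin{remark}
Let $C\subset\PP^n$ be a smooth complete intersection of type $(s,\dots,s)$, and let $E=\OO_C(l)$ with $0\leq l\leq s-\frac{n+1}{2}$. Then the theorem reads $\binom{l+n}{n}\leq(l+\frac{n+1}{2})^n/n!$, and the two leading terms in $l$ agree.
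\end{remark}

To prove Theorem \ref{thm clifford} we reduce modulo $p$ and tensor $E$ with the Frobenius direct image of a line bundle on $X$. This multiplies the number of sections by at least $p^n$. The new sections have Taylor expansions in the $n-1$ directions normal to the curve, and we count their leading terms. The count is a Riemann sum for the integral above.

The case of curves has consequences for cycles of every dimension.

\begin{theorem}\label{thm cycles}
Let $X$ be a smooth complex projective variety of dimension $n$, and let $0<k<n$. For every pseudo-effective $\alpha\in N_k(X)$ and all nef divisor classes $H_1,\dots,H_k$,
$$\alpha\cdot H_1\cdots H_k\geq\mob(\alpha)^{(n-k)/n}\prod_{i=1}^k\vol(H_i)^{1/n}.$$
If $H$ is big and nef and $\gamma\in N_k(X)$ is pseudo-effective with $H^k\cdot\gamma=0$, then $\mob(H^{n-k}+\gamma)=H^n$. In particular,
$$\mob(H^{n-k})=H^n.$$
\end{theorem}

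\begin{remark}
This answers \cite[Question 1.10]{Leh16} for the classes $H^{n-k}+\gamma$. For $1<k<n-1$ we do not determine the mobility of an arbitrary big class.
\end{remark}

For curves in projective space, complete intersections are optimal to second order as well.

\begin{theorem}\label{thm Pn}
Let $\ell$ be the class of a line in $\PP^n$, $n\geq2$. Then $\mc(d\ell)\leq d^{n/(n-1)}/n!+\frac{n+1}{2}d$ for all $d\geq1$, and
$$\mc(d\ell)\leq\frac{1}{n!}\Big(d^{1/(n-1)}+\frac{n+1}{2}\Big)^n$$
for all sufficiently large $d$. In particular, $\mc(s^{n-1}\ell)=\binom{s+n}{n}+O(s^{n-2})$ as $s\to\infty$.
\end{theorem}

Lastly, Theorem \ref{thm main} turns the numerical theory of \cite{Xia14, LX16} into statements about curves through general points. By \cite[Theorem 1.2]{LX16}, a big curve class has a unique Zariski decomposition $\alpha=P^{n-1}+\gamma$, where $P$ is big and nef, $\gamma$ is pseudo-effective and $P\cdot\gamma=0$. Part (1) below is the case of curves of Lehmann's log-concavity conjecture for the mobility (see \cite[Section 4]{FL17}).

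\begin{corollary}\label{cor morse}
Let $X$ be a smooth complex projective variety of dimension $n\geq 2$.
\begin{enumerate}
\item The function $\mob^{(n-1)/n}$ is concave on the pseudo-effective cone of curves.
\item The function $\mob$ is $\mathcal{C}^1$ on the big cone of curves. If $\alpha=P^{n-1}+\gamma$ is the Zariski decomposition of a big class, then $\mob(\alpha)=P^n$, and for every curve class $\beta$
$$\left.\frac{d}{dt}\right|_{t=0}\mob(\alpha+t\beta)=\frac{n}{n-1}P\cdot\beta.$$
\item If moreover $\beta$ is movable and $\mob(\alpha)-nP\cdot\beta>0$, then $\alpha-\beta$ is big and
$$\mob(\alpha-\beta)^{(n-1)/n}\geq\frac{\mob(\alpha)-nP\cdot\beta}{\mob(\alpha)^{1/n}}.$$
\end{enumerate}
\end{corollary}

\section{Technical preliminaries}

The letters $C,C'$ always denote smooth connected projective curves over an algebraically closed field.

\subsection{Vector bundles on curves}

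Semistability behaves badly in positive characteristic. We avoid it there by working with filtrations by line bundles, chosen beforehand over $\mathbb{C}$.

\begin{definition}
Let $\pi:C'\to C$ be a finite morphism. A vector bundle $E$ of rank $r$ on $C$ \emph{admits the weights} $w=(w_1,\dots,w_r)$ on $\pi$ if $\pi^*E$ has a filtration whose successive quotients are, in some order, line bundles $L_i$ of degree $w_i\deg\pi$.
\end{definition}

The same weights are then admitted on every further cover. If $E$ and $E'$ admit the weights $w$ and $w'$ on $\pi$, then $E^*$ admits the weights $-w_i$, and $E\otimes E'$ admits the weights $w_i+w'_j$. The bundle $\Sym^jE$ admits the weights $a\cdot w$, where $a\in\mathbb{N}^r$ and $|a|=j$. To see this, order lexicographically the monomials in a local frame adapted to the filtration.

\begin{lemma}\label{lem sections}
In any characteristic, if $E$ admits the weights $w_1,\dots,w_r$, then
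$$h^0(C,E)\leq r+\sum_{i=1}^r(w_i)_+.$$
If all the $w_i$ are negative, then $h^0(C,E)=0$.
\end{lemma}

\begin{proof}
Let $G\subset E$ be the subsheaf generated by the global sections, and let $s$ be its rank. There is an injection $\OO_C^{\oplus s}\to G$, whose cokernel has length $\deg G$. Hence $h^0(E)=h^0(G)\leq s+\deg G$. The filtration of $\pi^*E$ induces one on the subsheaf $\pi^*G$, whose quotients are subsheaves of the $L_i$. So $\deg\pi\cdot\deg G\leq\sum(\deg L_i)_+$, which gives the inequality. If all the $L_i$ have negative degree, then $\pi^*E$ has no sections.
\end{proof}

\begin{lemma}\label{lem weights}
Let finitely many vector bundles on a complex curve $C$ be given, and let $\varepsilon>0$. There is a finite cover on which each of these bundles $E$ admits weights $w_i$ with $|w_i-\mu_i(E)|<\varepsilon$ for all $i$.
\end{lemma}

\begin{proof}
In characteristic zero, pulling back by a finite cover preserves semistability, so it multiplies all Harder--Narasimhan slopes by the degree of the cover (see \cite[Lemma 6.4.12]{Laz04}). By composing covers, it is therefore enough to treat one bundle $E$. We use induction on its rank $r$, the case $r=1$ being trivial. If $E$ is not semistable, apply the induction hypothesis to the graded pieces of its Harder--Narasimhan filtration.

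Suppose that $E$ is semistable of slope $\mu$. On the bundle $\PP(E)$ of rank one quotients, let $\zeta$ be the tautological class and $\phi$ the class of a fibre. The class $\zeta-\mu\phi$ is nef by Miyaoka's criterion (see \cite[Proposition 6.4.11]{Laz04}), so $D=\zeta-(\mu-\eta)\phi$ is ample for every rational $\eta>0$. We have
$$D^{r-1}\cdot\phi=1,\qquad D^{r-1}\cdot\zeta=\mu+(r-1)\eta.$$
A general intersection of $r-1$ members of a very ample multiple of $D$ is thus a finite cover $\pi:C'\to C$ on which $\pi^*E$ has a quotient line bundle of degree $(\mu+(r-1)\eta)\deg\pi$. Let $K$ be the kernel. Its $r-1$ slopes, divided by $\deg\pi$, are at most $\mu$ and have sum $(r-1)(\mu-\eta)$. So they lie in $[\mu-(r-1)\eta,\mu]$. Take $\eta$ small and apply the induction hypothesis to $K$.
\end{proof}

\subsection{General points}

Let $f:C\to X$ be a morphism to a smooth $n$-fold with $df\neq0$, in any characteristic. The dual of the normal bundle is
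$$N_f^*=\ker\big(f^*\Omega_X\to\Omega_C\big).$$
It is a subbundle of $f^*\Omega_X$ of rank $n-1$, even if $f$ is not an immersion. The next two statements are standard, and in both of them $X$ is a smooth complex projective variety.

\begin{proposition}\label{prop interpolation}
Let $(x_1,\dots,x_b)\in X^b$ be very general. For every non-constant $f:C\to X$ and all $z_1,\dots,z_b\in C$ with $f(z_i)=x_i$, the evaluation map
$$H^0(C,N_f)\longrightarrow\bigoplus_{i=1}^bN_f|_{z_i}$$
is surjective.
\end{proposition}

\begin{proof}
By the theory of Hilbert schemes, all the data $(C,z_1,\dots,z_b,f)$ occur in countably many families. Each family consists of a smooth projective family of curves $\mathcal{C}\to S$ over a variety, sections $\sigma_1,\dots,\sigma_b$, and a morphism $\Phi:\mathcal{C}\to X$. Put $\ev=(\Phi\circ\sigma_i)_i:S\to X^b$. By generic smoothness and noetherian induction, we may stratify the bases so that, for each family, either $\ev$ is not dominant, or $S$ and $\ev$ are smooth. Choose $(x_1,\dots,x_b)$ outside the closures of the images of the non-dominant maps.

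The given data then form the fibre over a point $s\in S$ at which $d\ev$ is surjective. The composite
$$T_{\mathcal{C}}|_C\xrightarrow{d\Phi}f^*T_X\longrightarrow N_f$$
vanishes on $T_C$, so it factors through $T_sS\otimes\OO_C$. In this way each $v\in T_sS$ gives a section of $N_f$, whose value at $z_i$ is the image of $d(\Phi\circ\sigma_i)(v)\in T_{x_i}X$. These $b$ tangent vectors can be prescribed arbitrarily.
\end{proof}

When we speak of very general points, we require that they are distinct and that Proposition \ref{prop interpolation} holds for every subset of them.

\begin{lemma}\label{lem base locus}
Let $H$ be very ample and $1\leq b\leq h^0(X,H)-n$. The members of $|H|$ through $b$ general points have a finite base locus.
\end{lemma}

\begin{proof}
Embed $X$ in $\PP^N$ by $|H|$. A general linear subspace of dimension $N-n$ meets $X$ in a finite set which spans it (see \cite[Proposition 18.10]{Har92}). As $b\leq N-n+1$, there exist $b$ linearly independent points of $X$ whose span meets $X$ in a finite set. This is an open condition on $X^b$, by semicontinuity of the fibre dimension.
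\end{proof}

Intersecting $n-k$ general members of such a system gives, for $H$ very ample and $s\geq1$,
\begin{equation}\label{eq ci}
\mc(s^{n-k}H^{n-k})\geq h^0(X,sH)-n.
\end{equation}

\subsection{Frobenius direct images}\label{sec frobenius}

In this subsection the ground field is algebraically closed of characteristic $p>0$, and $F$ denotes the absolute Frobenius of any variety. For a vector bundle $V$ of rank $r$, let
$$\mathsf{T}(V)=\bigoplus_j\mathsf{T}^j(V)$$
be the quotient of the symmetric algebra of $V$ by the ideal generated by the $p$-th powers of the local sections of $V$. It has rank $p^r$. A local frame of $V$ gives a basis consisting of the monomials with all exponents less than $p$. If $V$ is a bundle on a curve and admits the weights $w$, then $F^*V$ admits the weights $pw_i$. As for symmetric powers, $\mathsf{T}(V)$ admits the weights $a\cdot w$ with $a\in\{0,\dots,p-1\}^r$.

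On a smooth variety, every Frobenius pull-back $F^*V$ has a canonical connection $\nabla$, for which the sections $1\otimes v$ are horizontal. It is compatible with pull-backs and tensor products.

Let $X$ be smooth of dimension $n$ and let $M$ be a line bundle on $X$. Then $F_*M$ is a vector bundle of rank $p^n$. We recall the canonical filtration (see \cite{Sun08, KS08}) of
$$F^*F_*M=\OO_X\otimes_{\OO_X^p}M,$$
where $\OO_X$ acts through the left factor. It is given by the powers of the ideal
$$\mathcal{J}=\ker\big(\OO_X\otimes_{\OO_X^p}\OO_X\to\OO_X\big).$$
Choose \'etale coordinates $x_1,\dots,x_n$ and a local generator $e$ of $M$, and put $\xi_i=1\otimes x_i-x_i\otimes1$. The $\xi_i$ generate $\mathcal{J}$ and satisfy $\xi_i^p=0$. The elements $\xi^a(1\otimes e)$, with $0\leq a_i<p$, form a basis of $F^*F_*M$. Sending $\xi_i$ to $dx_i$ gives isomorphisms, independent of the choices,
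\begin{equation}\label{eq graded}
\mathcal{J}^jF^*F_*M/\mathcal{J}^{j+1}F^*F_*M\cong M\otimes\mathsf{T}^j(\Omega_X).
\end{equation}
Since $1\otimes x_i$ and $1\otimes e$ are horizontal, the connection is given by
\begin{equation}\label{eq connection}
\nabla\big(\xi^a(1\otimes e)\big)=-\sum_{i=1}^n\frac{\partial\xi^a}{\partial\xi_i}(1\otimes e)\otimes dx_i.
\end{equation}

\section{Proof of the main results}

We start with two estimates, both obtained by taking leading terms in the directions normal to a curve. The first is a form of the classical count of sections along a subvariety with ample normal bundle (see \cite{Har68, Bos01}). We give the proof because the constant matters.

\begin{lemma}\label{lem volume}
Let $X$ be a smooth complex projective variety of dimension $n\geq2$, and let $f:C\to X$ be non-constant with $\mu:=\mu_{n-1}(N_f)>0$. Then the class $f_*[C]$ is movable and $\mu\leq\mathfrak{M}(f_*[C])$.
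\end{lemma}

\begin{proof}
Let $L$ be a big line bundle and put $\lambda=\deg f^*L$. Let $V_j\subset H^0(X,mL)$ be the space of sections which vanish to order at least $j$ at every point of $f(C)$. This is a decreasing filtration, and $V_j=0$ for large $j$. The $j$-jet of $s\in V_j$ pulls back to a section of $f^*(mL\otimes\Sym^j\Omega_X)$, which is zero exactly when $s\in V_{j+1}$. Near a general point of $f(C)$, the section $s$ lies in the $j$-th power of the ideal of $f(C)$. So its $j$-jet takes values in the subbundle $f^*(mL)\otimes\Sym^jN_f^*$ generically, and hence everywhere. We get injections
$$V_j/V_{j+1}\hookrightarrow H^0\big(C,f^*(mL)\otimes\Sym^jN_f^*\big).$$

Fix $0<\nu<\mu$. By Lemma \ref{lem weights}, $N_f$ admits weights which are all at least $\nu$. The bundle on the right therefore admits weights which are all at most $m\lambda-j\nu$. As $L$ is big, Lemma \ref{lem sections} shows that $\lambda\geq0$, and that
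$$h^0(X,mL)\leq\sum_{0\leq j\leq m\lambda/\nu}\binom{j+n-2}{n-2}(m\lambda-j\nu+1)=\frac{\lambda^n}{\nu^{n-1}}\cdot\frac{m^n}{n!}+O(m^{n-1}).$$
Letting $m\to\infty$ and then $\nu\to\mu$, we find
$$L\cdot f_*[C]\geq\mu^{(n-1)/n}\vol(L)^{1/n}.$$
By homogeneity and continuity this holds for all big real classes $L$. Hence $f_*[C]$ is movable by \cite{BDPP13}, and $\mathfrak{M}(f_*[C])\geq\mu$.
\end{proof}

The second estimate is the key point of the paper. It applies to an arbitrary bundle on the curve, which need not extend to any neighbourhood of the curve in $X$.

\begin{lemma}\label{lem key}
Let $X$ be a smooth variety over an algebraically closed field of characteristic $p>0$, and let $f:C\to X$ be a morphism with $df\neq0$. For every line bundle $M$ on $X$ and every vector bundle $E$ on $C$,
$$h^0\big(C,E\otimes f^*F_*M\big)\leq h^0\big(C,F^*E\otimes f^*M\otimes\mathsf{T}(N_f^*)\big).$$
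\end{lemma}

\begin{proof}
Put $V=E\otimes f^*F_*M$. As Frobenius commutes with $f$,
$$F^*V=F^*E\otimes f^*(F^*F_*M).$$
Let $W$ be the vector space of global horizontal sections of $F^*V$. The map $v\mapsto1\otimes v$ from $H^0(C,V)$ to $W$ is injective and $p$-linear. Since the ground field is perfect, $h^0(C,V)\leq\dim W$.

The canonical filtration of $F^*F_*M$ is a finite filtration by subbundles. It induces a filtration of $F^*V$, and hence a filtration $W=W_0\supset W_1\supset\cdots$ which ends with $0$. By \eqref{eq graded}, taking leading terms gives injections
$$W_j/W_{j+1}\hookrightarrow H^0\big(C,F^*E\otimes f^*M\otimes\mathsf{T}^j(f^*\Omega_X)\big).$$
It suffices to show that the leading term of each $\sigma\in W_j$ takes values in the subbundle $F^*E\otimes f^*M\otimes\mathsf{T}^j(N_f^*)$. This is trivial for $j=0$, and for $j\geq1$ it can be checked over the function field $K$ of $C$.

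Choose $x_i$ and $e$ as in Section \ref{sec frobenius}, on an open set meeting $f(C)$. Choose also a basis of $E$ over $K$, which gives a horizontal basis of $F^*E$. Each component of $\sigma$ is then a truncated polynomial
$$u=\sum_{|a|\geq j}c_a\xi^a\in K[\xi_1,\dots,\xi_n]/(\xi_1^p,\dots,\xi_n^p).$$
Let $\partial$ be a non-zero rational vector field on $C$, and consider the $K$-linear derivation
$$\delta=\sum_{i=1}^n\partial(f^*x_i)\frac{\partial}{\partial\xi_i}.$$
By \eqref{eq connection}, the equation $\nabla_\partial\sigma=0$ says that
$$\sum_{|a|\geq j}\partial(c_a)\xi^a=\delta(u).$$
The left side has no term of degree $j-1$. Therefore the part $u_j$ of degree $j$ of $u$ satisfies $\delta(u_j)=0$.

On elements of degree one, $\delta$ is the map $f^*\Omega_X\to\Omega_C$ followed by contraction with $\partial$. It is non-zero, and its kernel is $N_f^*\otimes K$. So we can choose a $K$-basis $\eta_0,\dots,\eta_{n-1}$ of $f^*\Omega_X\otimes K$ such that $\eta_1,\dots,\eta_{n-1}$ span $N_f^*\otimes K$ and $\delta=\partial/\partial\eta_0$. In $K[\eta_0,\dots,\eta_{n-1}]/(\eta_0^p,\dots,\eta_{n-1}^p)$ all exponents are less than $p$, so an element killed by $\partial/\partial\eta_0$ does not involve $\eta_0$. Thus $u_j\in\mathsf{T}^j(N_f^*)\otimes K$, as required.
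\end{proof}

\subsection{Theorem \ref{thm main}}

We deduce Theorem \ref{thm main} from Theorem \ref{thm clifford}, which is proved independently in the next subsection.

\begin{proof}[Proof of Theorem \ref{thm main}]
Take $B$ as in Theorem \ref{thm clifford}. After replacing it by a multiple, we may assume that it has degree at least $1$ on every curve. On $\PP^n$ no replacement is needed.

We first prove (1), which is clear for $b\leq1$. Suppose that $b\geq2$, let $f:C\to X$ be the normalization of $\Gamma$, and choose preimages $z_1,\dots,z_b$ of the given points. Let $N_f\to Q$ be the last quotient of the Harder--Narasimhan filtration. The bundle $Q$ is semistable, of some rank $r\geq1$ and of slope $\mu=\mu_{n-1}(N_f)$. By Proposition \ref{prop interpolation}, the map $H^0(C,Q)\to\bigoplus Q|_{z_i}$ is surjective. Hence
$$h^0(C,Q)\geq rb.$$
Moreover, there are $r$ sections of $Q$ which vanish at $z_1$ and form a basis at $z_2$. Their determinant shows that $\mu>0$. By Lemma \ref{lem volume},
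\begin{equation}\label{eq slope}
0<\mu\leq\mathfrak{M}(\Gamma).
\end{equation}

Now apply Theorem \ref{thm clifford} to $E=Q$. All slopes of $Q$ equal $\mu$, and all slopes of $N_f$ are at least $\mu$. After dividing by $r$ we obtain
\begin{equation}\label{eq integral}
b\leq\int_{[0,1]^{n-1}}\Big(\mu+B\cdot\Gamma-\mu\sum_jt_j\Big)_+dt.
\end{equation}
Since $\int_{[0,1]^{n-1}}(1-\sum t_j)_+\,dt=1/n!$, it follows that
\begin{equation}\label{eq linear}
b\leq\frac{\mu}{n!}+B\cdot\Gamma.
\end{equation}
Together with \eqref{eq slope}, this proves (1).

For (2), we may assume that $b=\mc(\alpha)>0$. Choose $b$ very general points and an effective cycle $\sum m_i\Gamma_i$ of class $\alpha$ containing them. Apply (1) to each $\Gamma_i$ and to the points which lie on it. For every big and nef class $A$ with $\vol(A)=1$, we get
\begin{equation}\label{eq sum}
b\leq\sum_i\Big(\frac{(A\cdot\Gamma_i)^{n/(n-1)}}{n!}+B\cdot\Gamma_i\Big)\leq\frac{(A\cdot\alpha)^{n/(n-1)}}{n!}+B\cdot\alpha.
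\end{equation}
Taking the infimum over $A$ gives (2).

Finally, apply (2) to $m\alpha$ and let $m\to\infty$. The term $mB\cdot\alpha$ is negligible compared with $m^{n/(n-1)}$. Thus $\mob(\alpha)\leq(A\cdot\alpha)^{n/(n-1)}$ for each $A$ as above and each pseudo-effective integral class $\alpha$. By the homogeneity and continuity of $\mob$, this extends to all pseudo-effective real classes. Hence $\mob\leq\hvol$. The opposite inequality is the first half of \eqref{eq LX}.
\end{proof}

\begin{remark}
Lehmann and Xiao also define a mobility $\mob_{mov}$, which counts only families whose general member is a sum of irreducible movable curves. They prove that $\mob_{mov}=\mathfrak{M}$ on the interior of the movable cone, provided that $\mob(A^{n-1})=A^n$ for ample divisors on smooth projective varieties \cite[Theorem 1.9]{LX19}. By Theorem \ref{thm main}, this equality now holds unconditionally.
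\end{remark}

\subsection{Theorem \ref{thm clifford}}

\begin{proof}[Proof of Theorem \ref{thm clifford}]
\emph{Step 1: the choice of $B$.} Choose a finitely generated subring $R_0\subset\mathbb{C}$, a smooth projective model of $X$ over $R_0$ with geometrically connected fibres, and a relatively very ample line bundle $A$ on this model. Replace $A$ by a large multiple. By relative Serre vanishing and base change, we then have $H^i(X_p,lA)=0$ for all $i,l\geq1$ and every geometric fibre $X_p$. Here the subscript records the characteristic $p>0$ of the fibre. Put
$$B=(n+1)A,\qquad M_p=(n+1)pA.$$
We claim that for every morphism $f_p:C_p\to X_p$ from a smooth connected projective curve, and every vector bundle $E_p$ on $C_p$,
\begin{equation}\label{eq amplify}
p^n\,h^0(C_p,E_p)\leq h^0\big(C_p,E_p\otimes f_p^*F_*M_p\big).
\end{equation}
Indeed, for $1\leq i\leq n$ the projection formula gives
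$$H^i\big(X_p,F_*M_p\otimes\OO(-iA)\big)=H^i\big(X_p,(n+1-i)pA\big)=0.$$
So $F_*M_p$ is $0$-regular, and hence globally generated by Mumford's theorem. Choosing $p^n$ sections which form a basis at one point of $C_p$, we get an injection $\OO_{C_p}^{\oplus p^n}\to f_p^*F_*M_p$. Tensoring with $E_p$ proves \eqref{eq amplify}.

For $X=\PP^n$ we take instead $A=\OO(1)$ and $B=\frac{n+1}{2}A$, and for odd $p$ we put $M_p=\OO(q)$ with $q=(n+1)(p-1)/2$. Sorting monomials by their exponents modulo $p$ gives
$$F_*\OO(q)=\bigoplus_u\OO\Big(\frac{q-|u|}{p}\Big),$$
where $u$ runs over the $p^n$ elements of $\{0,\dots,p-1\}^{n+1}$ with $|u|\equiv q$ modulo $p$. The involution $u_i\mapsto p-1-u_i$ shows that $\OO(l)$ and $\OO(-l)$ occur equally often. For $l>0$, two sections of $f_p^*\OO(l)$ without common zeros give an exact sequence
$$0\to E_p(-l)\to E_p^{\oplus2}\to E_p(l)\to0,$$
so that $2h^0(E_p)\leq h^0(E_p(-l))+h^0(E_p(l))$. Hence \eqref{eq amplify} holds for this choice too. In both cases $M_p$ is a multiple of $A$, and $M_p/p$ tends to $B$.

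\emph{Step 2: reduction modulo $p$.} Now let $f:C\to X$ and $E$ be given over $\mathbb{C}$, and fix $\varepsilon>0$. By Lemma \ref{lem weights}, there is a cover $\pi:C'\to C$ on which $E$ and $N_f$ admit weights $w=(w_1,\dots,w_r)$ and $v=(v_1,\dots,v_{n-1})$ within $\varepsilon$ of their slopes.

The curves, the maps $f$ and $\pi$, the bundle $E$, the subbundle $N_f^*\subset f^*\Omega_X$ and the two filtrations are all defined over a finitely generated ring $R$ with $R_0\subset R\subset\mathbb{C}$. After inverting an element of $R$, the following holds on every geometric fibre. The curves are smooth and connected, $\pi$ is finite of the same degree, $df$ is non-zero with the given subbundle as kernel, and the quotients of the filtrations are line bundles of the same degrees as over $\mathbb{C}$.

For every large prime $p$ there is a homomorphism $R\to\overline{\mathbb{F}}_p$. Denote the corresponding fibres by $f_p:C_p\to X_p$ and $E_p$. Then $E_p$ and $N_{f_p}$ admit the weights $w$ and $v$, which do not depend on $p$. By semicontinuity, $h^0(C,E)\leq h^0(C_p,E_p)$.

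\emph{Step 3: the count.} The bundle $F^*E_p\otimes f_p^*M_p\otimes\mathsf{T}(N_{f_p}^*)$ has rank $rp^{n-1}$. It admits the weights
$$pw_i+\deg f_p^*M_p-a\cdot v,\qquad1\leq i\leq r,\quad a\in\{0,\dots,p-1\}^{n-1}.$$
Combining \eqref{eq amplify}, Lemma \ref{lem key} and Lemma \ref{lem sections}, and dividing by $p^n$, we obtain
$$h^0(C,E)\leq\frac{r}{p}+\sum_{i=1}^r\frac{1}{p^{n-1}}\sum_a\Big(w_i+\frac{\deg f_p^*M_p}{p}-\frac{a}{p}\cdot v\Big)_+.$$
As $p\to\infty$, the number $\deg f_p^*M_p/p$ tends to $\deg f^*B$, and the inner sums are Riemann sums. Therefore
$$h^0(C,E)\leq\sum_{i=1}^r\int_{[0,1]^{n-1}}\big(w_i+\deg f^*B-t\cdot v\big)_+dt.$$
Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{remark}
Counting sections of Frobenius pull-backs on a curve by means of Harder--Narasimhan slopes, and letting $p\to\infty$, is familiar from Hilbert--Kunz theory; see \cite{Bre06, Tri07}. The canonical filtration and its connection are used in \cite{Sun08, KS08} to study the stability of Frobenius direct images. In Lemma \ref{lem key} they serve to replace $f^*\Omega_X$ by the conormal bundle, and the negativity of that bundle produces the simplex responsible for the factor $1/n!$.
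\end{remark}

\subsection{Theorem \ref{thm cycles}}

We cut a cycle down to a curve by divisors of the least possible degree through the same points.

\begin{proof}[Proof of Theorem \ref{thm cycles}]
By homogeneity and continuity, we may assume that $\alpha$ is integral with $\mob(\alpha)>0$, and that the $H_i$ are very ample. Let $m\to\infty$ along a sequence for which $b=\mc(m\alpha)$ satisfies
$$n!\,b=(1+o(1))\,m^{n/(n-k)}\mob(\alpha).$$
For $1\leq i\leq k-1$, let $s_i$ be the least positive integer with $h^0(X,s_iH_i)\geq b+n$. Since $b\to\infty$,
$$s_i=(1+o(1))\big(n!\,b/H_i^n\big)^{1/n}.$$

Choose $b$ very general points, for which Lemma \ref{lem base locus} applies to each $s_iH_i$, and an effective cycle $Z$ of class $m\alpha$ through them. The base loci are finite, so we can choose successively divisors $D_i\in|s_iH_i|$ through these points such that $D_i$ contains no component of $Z\cdot D_1\cdots D_{i-1}$. Then $Y=Z\cdot D_1\cdots D_{k-1}$ is an effective $1$-cycle whose support contains the $b$ points. Put
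$$e=H_k\cdot Y=m\,s_1\cdots s_{k-1}\,(\alpha\cdot H_1\cdots H_k).$$
Fix $c>0$ such that $cH_k-B$ is ample. By \eqref{eq sum},
$$b\leq\frac{e^{n/(n-1)}}{n!\,(H_k^n)^{1/(n-1)}}+ce.$$
Thus $e\to\infty$, the last term is negligible, and
$$e\geq(1-o(1))(n!\,b)^{(n-1)/n}(H_k^n)^{1/n}.$$
Dividing by $s_1\cdots s_{k-1}$ gives
$$m\,(\alpha\cdot H_1\cdots H_k)\geq(1-o(1))(n!\,b)^{(n-k)/n}\prod_{i=1}^k(H_i^n)^{1/n}.$$
The asserted inequality follows on dividing by $m$ and passing to the limit.

Now take $\alpha=H^{n-k}+\gamma$ and $H_1=\dots=H_k=H$. Since $\alpha\cdot H^k=H^n>0$, the inequality gives $\mob(\alpha)\leq H^n$. Conversely, \eqref{eq ci} shows that $\mob(H^{n-k})\geq H^n$ for very ample $H$, and adding an effective class does not decrease the mobility count. By homogeneity and continuity, $\mob(H^{n-k}+\gamma)\geq H^n$ for all nef $H$ and all pseudo-effective $\gamma$.
\end{proof}

\subsection{Theorem \ref{thm Pn}}

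\begin{proof}[Proof of Theorem \ref{thm Pn}]
Put $c=(n+1)/2$ and $\varphi(d)=(d^{1/(n-1)}+c)^n/n!$. The first inequality is \eqref{eq sum}, with $A$ a hyperplane and $B=cA$.

For the second, consider first an irreducible curve of large degree $d$ through $b\geq2$ very general points. Write the minimal slope of the normal bundle of its normalization as $\mu=xd$. By \eqref{eq slope}, $0<x\leq d^{1/(n-1)}$. If $x<(n-1)c$, then \eqref{eq linear} gives $b\leq2cd\leq\varphi(d)$. Otherwise we extend the integral in \eqref{eq integral} to the whole positive orthant and get
$$b\leq\frac{d}{n!}\cdot\frac{(x+c)^n}{x^{n-1}}.$$
The right side is increasing for $x\geq(n-1)c$, and it equals $\varphi(d)$ at $x=d^{1/(n-1)}$. So $b\leq\varphi(d)$ again.

Next consider an effective cycle of large degree $d$ through $b$ very general points. Let $d_1$ be the largest degree of an irreducible curve in its support. If $d_1\leq d/2$, the first inequality of \eqref{eq sum} gives
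$$b\leq\frac{d\,(d/2)^{1/(n-1)}}{n!}+cd\leq\varphi(d).$$
If $d_1>d/2$, the rest of the cycle has degree $e=d-d_1<d_1$. Apply the irreducible case to the largest component and \eqref{eq sum} to the rest. For large $d$ this yields
$$b\leq\varphi(d_1)+e\Big(\frac{d_1^{1/(n-1)}}{n!}+c\Big)\leq\varphi(d_1)+\frac{n}{n-1}\cdot\frac{e\,d_1^{1/(n-1)}}{n!}\leq\varphi(d).$$
The last step uses $\varphi'(y)\geq\frac{n}{n-1}\,y^{1/(n-1)}/n!$.

Finally, $\mc(s^{n-1}\ell)\geq\binom{s+n}{n}-n$ by \eqref{eq ci}, while $\varphi(s^{n-1})=(s+c)^n/n!=\binom{s+n}{n}+O(s^{n-2})$.
\end{proof}

\subsection{Corollary \ref{cor morse}}

\begin{proof}[Proof of Corollary \ref{cor morse}]
By Theorem \ref{thm main} we may replace $\mob$ by $\hvol$ throughout. Then (1) holds because $\hvol^{(n-1)/n}$ is an infimum of linear functions, and (2) is \cite[Theorems 1.6 and 1.9]{LX16}.

For (3) we follow \cite{Xia14, LX16}. Let $A$ be big and nef. By \eqref{eq morse}, the class $P-tA$ is big for $0\leq t<P^n/(nP^{n-1}\cdot A)$. Intersecting with the movable class $\beta$ gives
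$$P^n\,(A\cdot\beta)\leq n\,(A\cdot P^{n-1})(P\cdot\beta).$$
Using $A\cdot\gamma\geq0$ and then the Khovanskii--Teissier inequality, we get
$$A\cdot(\alpha-\beta)\geq(A\cdot P^{n-1})\Big(1-\frac{nP\cdot\beta}{P^n}\Big)\geq\vol(A)^{1/n}\,\frac{P^n-nP\cdot\beta}{(P^n)^{1/n}}>0.$$
So $\alpha-\beta$ is pseudo-effective, and taking the infimum over $A$ gives the stated bound. In particular $\mob(\alpha-\beta)>0$, so $\alpha-\beta$ is big.
\end{proof}

\end{document}
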